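\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\W}{\mathscr{W}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\T}{\mathscr{T}}
\newcommand{\U}{\mathscr{U}}
\newcommand{\Q}{\mathscr{Q}}
\newcommand{\Ao}{\mathring{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Area}{\operatorname{Area}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Jorge--Meeks surfaces as singularities of the Willmore flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
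\maketitle

\begin{abstract}
We show that for every $k\geq 3$, the Jorge--Meeks minimal sphere with $k$ catenoidal ends is a blow-up limit of the Willmore flow of immersed spheres in $\R^3$. The initial energy can be taken arbitrarily close to $4\pi k$, which is optimal. In particular the trinoid, one of the three candidates in the classification of Lamm and Nguyen, does occur. The proof uses a symmetry which forces a point of multiplicity $k$, the inversion at this point, and a logarithmic lower bound for the gradient of the energy that comes from the Jacobi operator of the minimal surface.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Definitions and statement of main results}

A singularity of the Willmore flow is modelled on a complete Willmore surface, and it is a basic problem to decide which surfaces arise in this way. We study it for flows of spheres. For an immersion $\Psi$ of an oriented surface into $\R^3$, let $g$ be the induced metric, $\mu$ its area measure, $n$ the unit normal and $K$ the Gauss curvature. Let $A$ be the second fundamental form, $\Ao$ its trace-free part and $H=\frac12\operatorname{tr}A$. The Willmore energy and its gradient are
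\[
W(\Psi)=\int H^2\,d\mu,\qquad \E=\Delta_gH+|\Ao|^2H .
\]
We say that $\Psi$ is Willmore if $\E=0$, and we write $\|\E\|$ for the norm of $\E$ in $L^2(\mu)$. Every smooth immersion $\Psi_0$ of a closed surface starts a unique maximal solution $(\Psi_t)_{0\leq t<T}$, $T\leq\infty$, of the Willmore flow $\partial_t\Psi=-\E n$. Along it,
\begin{equation}\label{evol}
\frac{d}{dt}W=-\|\E\|^2,\qquad \frac{d}{dt}\Area=2\int H\E\,d\mu .
\end{equation}

\begin{defi}
A \emph{blow-up} of the flow is a proper Willmore immersion, other than a union of planes, which is a smooth local limit up to reparametrisation of $r_j^{-1}(\Psi_{t_j}-x_j)$, where $t_j\to T$, $r_j\to0$ and $x_j\in\R^3$.
\end{defi}

Kuwert and Sch\"atzle constructed blow-ups when curvature concentrates \cite{KS1,KS2}, and proved that spheres with $W\leq8\pi$ converge to round spheres \cite{KS3}. Following numerical work of Mayer and Simonett \cite{MaSi}, Blatt \cite{Blatt} found rotationally symmetric spheres with energy slightly above $8\pi$ whose rescaled limits contain a catenoid. Lamm and Nguyen \cite{LN} then showed that for spheres with $W\leq16\pi$ there are only three possible models: the catenoid, Enneper's surface and a trinoid. For the range $W\leq12\pi$, see also M\"ader-Baumdicker and Seidel \cite{MBS}. These works leave open whether a trinoid can actually form. We show that it can, and that the number of ends of a blow-up of spheres is unbounded.

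We identify $S^2$ with $\C\cup\{\infty\}$ and $\R^3$ with $\C\times\R$. Let $k\geq3$ and $E=\{z^k=1\}$. The $k$-noid of Jorge and Meeks \cite{JM} is the complete conformal minimal immersion $\Phi:S^2\setminus E\to\R^3$ given by
\begin{equation}\label{noid}
\Phi(z)=\left(\int_0^z\frac{d\zeta}{(1-\zeta^k)^2}-\overline{\int_0^z\frac{\zeta^{2k-2}\,d\zeta}{(1-\zeta^k)^2}}\ ,\ \ \frac1k\Re\frac{1+z^k}{1-z^k}\right).
\end{equation}
It has $k$ catenoidal ends, and for $k=3$ it is the symmetric trinoid.

\begin{theorem}\label{main}
For every $k\geq3$ and $\delta>0$ there is a smooth immersion $\Psi_0:S^2\to\R^3$ with
\[
W(\Psi_0)<4\pi k+\delta
\]
whose Willmore flow has a blow-up, and such that every blow-up is the Jorge--Meeks $k$-noid with multiplicity one, up to translation and dilation. No flow with $W(\Psi_0)\leq4\pi k$ has this blow-up.
\end{theorem}

The conclusion holds for an open set of initial data among the immersions with the symmetries of $\Phi$. We do not decide whether $T$ is finite, and Enneper's surface is not treated here.

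\subsection{Organisation of the paper}

The initial surface consists of $k$ unit spheres joined by a small $k$-noid, each sphere bending back around the $k$-noid. This forces the surface to cross its axis of symmetry at a point of multiplicity $k$. After the inversion at that point, $W-4\pi k$ becomes the integral of the square of the mean curvature. The use of forced multiple points together with the inequality of Li and Yau \cite{LY} goes back to Kusner \cite{Kusner}.

In section \ref{trap} we turn this observation into a non-empty family $\T_\delta$ of spheres that the flow cannot leave. Each $\Psi\in\T_\delta$ contains an approximate $k$-noid, whose size is denoted by $\ell(\Psi)$. A flow in $\T_\delta$ might still expand forever with bounded curvature. This is excluded by the following estimate, proved in section \ref{gradient}.

\begin{theorem}\label{grad}
If $\delta$ is small, there is $c>0$ such that for all $\Psi\in\T_\delta$,
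\[
\Area(\Psi)\,\|\E\|\geq\frac{c}{\log\left(2+\Area(\Psi)/\ell(\Psi)^2\right)} .
\]
\end{theorem}

In section \ref{blowup} we identify the blow-ups, by showing that the symmetry makes Bryant's quartic differential vanish, and we prove theorem \ref{main}.

\section{An invariant family of symmetric spheres}\label{trap}

\subsection{Definitions and notations}

The integer $k\geq3$ is fixed, and constants may depend on it. In a conformal coordinate we write $g=e^{2u}|dw|^2$ and $D_r=\{|w|<r\}$, and $\nabla$, $\Delta$ are the flat operators. We have
\begin{equation}\label{basic}
\begin{gathered}
\Delta\Psi=2H\,\partial_1\Psi\times\partial_2\Psi,\qquad -\Delta u=Ke^{2u},\qquad |\nabla^2\Psi|^2=4e^{2u}|\nabla u|^2+e^{4u}|A|^2,\\
K=H^2-\tfrac12|\Ao|^2,\qquad |A|^2=2|\Ao|^2+2K .
\end{gathered}
\end{equation}
The measure $|\Ao|^2d\mu$ is M\"obius invariant, and for a sphere its mass is $2W-8\pi$. For $y\in\R^3$, let
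\[
H^y=H+2\frac{\langle\Psi-y,n\rangle}{|\Psi-y|^2}.
\]
Then $(H^y)^2d\mu$ is the Willmore integrand of the surface inverted at $y$. Integrating $\Delta_g\log|\Psi-y|^2=(H^y)^2-H^2$ over a closed surface gives the Li--Yau inequality with its remainder (compare \cite{Simon}):
\begin{equation}\label{LY}
W(\Psi)=4\pi\,\#\Psi^{-1}(y)+\int(H^y)^2\,d\mu .
\end{equation}
For an immersion $X$ of any surface, we also use the Willmore energy measured in $S^3$,
\[
\W(X)=\int\left\{\Big(H+\frac{2\langle X,n\rangle}{1+|X|^2}\Big)^2+\frac{4}{(1+|X|^2)^2}\right\}d\mu
=\int\left\{H^2+\Delta_g\log(1+|X|^2)\right\}d\mu .
\]
Its integrand is non-negative, and $\W=W$ for closed surfaces. Suppose that $X$ is conformal on a finitely punctured closed Riemann surface, that $W(X)$ and $\W(X)$ are finite, and that $|X|\asymp|w|^{-m_p}$ at each puncture $p$. The divergence theorem then gives
\begin{equation}\label{ends}
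\W(X)=W(X)+4\pi\sum_pm_p .
\end{equation}

We need the following result of M\"uller--\v{S}ver\'ak \cite{MS} and H\'elein \cite{Helein}; see also \cite[section 2]{KL}.

\begin{lemma}\label{helein}
There are constants $\eps_*,C>0$ such that, for every conformal immersion of a disc with $\int|A|^2d\mu\leq\eps_*$, the function $u$ is the sum of a harmonic function and a function $v$ with $\|v\|_\infty+\|\nabla v\|_2\leq C\int|A|^2d\mu$.
\end{lemma}

\begin{lemma}\label{bilip}
Let $X_j$ be conformal immersions of a fixed disc centred at $0$, with $u_j$ uniformly bounded and $\lim_{r\to0}\limsup_j\int_{D_r}|A_j|^2d\mu_j=0$. Then for large $j$ the maps $X_j$ are uniformly bi-Lipschitz on a fixed smaller disc.
\end{lemma}

\begin{proof}
Apply lemma \ref{helein} on $D_r$, the gradient estimate to the bounded harmonic part, and \eqref{basic}. We find that $\limsup_j\|\nabla^2X_j\|_{L^2(D_{r^2})}\to0$ as $r\to0$. Given two points near $0$ at distance $s$, consider the disc having them as a diameter. By the Sobolev--Poincar\'e inequality, $X_j$ is within $Cs\|\nabla^2X_j\|_2$ of an affine map on this disc, and the linear part of this map is within $C\|\nabla^2X_j\|_2$ of $\nabla X_j$ in quadratic mean. The singular values of $\nabla X_j$ equal $e^{u_j}$, so the lower bound follows. The upper bound is immediate.
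\end{proof}

\subsection{Rigidity of the Jorge--Meeks surface}

Let $G$ be the group generated by $z\mapsto e^{2\pi i/k}z$, $z\mapsto\bar z$ and $z\mapsto1/\bar z$. These generators act on $\R^3$ respectively by the rotation of angle $2\pi/k$ about the $x_3$-axis, by $x_2\mapsto-x_2$ and by $x_3\mapsto-x_3$. We call a map \emph{symmetric} if it is $G$-equivariant. The mean curvature of a symmetric immersion is $G$-invariant. The only orbits in $S^2$ with fewer than $2k$ points are $\{0,\infty\}$, $E$ and $\{z^k=-1\}$.

In the coordinate $w=\log z$, the two forms integrated in \eqref{noid} are $e^{\mp(k-1)w}\,dw/(4\sinh^2(kw/2))$. It follows that $\Phi$ is symmetric and that near $z=1$,
\begin{equation}\label{exp}
\Phi=-\frac{2}{k^2}\Big((k-1)\log|w|,\ \Im\frac1w,\ \Re\frac1w\Big)+\text{a smooth map},\qquad
e^{u_\Phi}=\frac{\cosh((k-1)\Re w)}{2|\sinh(kw/2)|^2}.
\end{equation}
Up to an isometry, the Gauss map of $\Phi$ is $z^{k-1}$, so $\int|A_\Phi|^2d\mu_\Phi=8\pi(k-1)$. Let $B=\{|z|\leq\frac12\}$. By \eqref{noid}, $\Phi_3>0$ on $B$ and $\Phi_1(\frac12)>0$. For $\eta>0$ we define the weakly compact set
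\[
\U=\left\{X\in W^{1,4}(B,\R^3):\ \|X-\Phi\|_{W^{1,4}(B)}\leq\eta,\quad X_1(\tfrac12)=\Phi_1(\tfrac12)\right\}.
\]
We take $\eta$ so small that $2\eta<\|\nabla\Phi\|_{L^4(B)}$, and that $X_3\geq\frac12\min_B\Phi_3$ for all $X\in\U$.

\begin{lemma}\label{rigid}
If $\eta$ is small enough, the following holds for every $X\in\U$ and every finite set $S\subset S^2$.
\begin{itemize}
\item[\rm(i)] If $X$ extends to a symmetric, weakly conformal, harmonic map on $S^2\setminus S$ with $\W(X)<4\pi(k+1)$, then $X=\Phi$.
\item[\rm(ii)] If $X$ is a conformal $W^{2,2}_{\rm loc}$ immersion of the interior of $B\setminus S$, there is no $h\geq0$ such that $H^{he_3}$ and $H^{-he_3}$ both vanish almost everywhere on $\{X\neq\pm he_3\}$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The function $v=\log(1+|X|^2)$ is non-negative and subharmonic, and $\Delta v$ has finite mass $\W(X)$. At a puncture its circular means are therefore $O(\log\frac1{|w|})$. By the mean value inequality, so is $v$. Hence $X$ is the real part of a meromorphic map plus a real vector times $\log|w|$. If there is no pole, conformality excludes the logarithm. If there is a pole of order $m$, its leading coefficient is a null vector, so $|X|\asymp|w|^{-m}$. By \eqref{ends}, the orders of the poles add up to at most $k$. As $X$ is not constant, the poles form exactly one of the three short orbits.

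Suppose that the poles are $0$ and $\infty$. Their order is at most $k/2<k-1$. By symmetry $X=(\alpha(z+1/\bar z),\beta\log|z|)$ with $\alpha,\beta\in\R$, and conformality gives $\beta=\pm2\alpha$.

Suppose that the set of poles is $E$; the third orbit is treated in the same way after a rotation. The poles are simple. The two reflections fixing $z=1$ show that the singular part there is
\[
\Big(\alpha\log|w|,\ \beta\Im\frac1w,\ \gamma\Re\frac1w\Big),\qquad \alpha,\beta,\gamma\in\R,
\]
and conformality gives $\beta=\pm\gamma\neq0$. The singular part determines $X$, because a bounded symmetric harmonic map is zero. So if there are two solutions for given $\beta$ and $\gamma$, then all of them have the form $X^0+\alpha X^1$, where $X^1$ has singular part $(\log|w|,0,0)$. Since $\partial X^1\cdot\partial X^1\not\equiv0$, conformality holds for at most two values of $\alpha$.

There are thus finitely many maps up to a real factor, and the value of $X_1(\frac12)$ fixes this factor. By analyticity they are distinct on $B$, so for small $\eta$ only $\Phi$ lies in $\U$.

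(ii) Otherwise there are such maps $X_j\to\Phi$ in $W^{1,4}(B)$, with $h_j\to h\in[0,\infty]$. We work on a closed disc in $B$ on which $\Phi$ avoids the $x_3$-axis. If $h<\infty$, the functions $H_j=-2\langle X_j-h_je_3,n_j\rangle/|X_j-h_je_3|^2$ are bounded and converge in measure. The first equation of \eqref{basic} holds across the exceptional points, which have zero capacity. In the limit it gives $\langle\Phi-he_3,n_\Phi\rangle=0$. If $h=\infty$, we subtract the two equations and see that $n_j$ is orthogonal to
\[
\frac{h_j}{2}\left(\frac{X_j+h_je_3}{|X_j+h_je_3|^2}-\frac{X_j-h_je_3}{|X_j-h_je_3|^2}\right)\longrightarrow e_3 .
\]
So an open piece of $\Phi$ lies in a cone or in a cylinder. This is impossible, since $K_\Phi$ has only isolated zeros.
\end{proof}

We fix such an $\eta$ for the rest of the paper.

\subsection{Compactness}

\begin{defi}
For a symmetric conformal immersion $\Psi:S^2\to\R^3$, let $\ell(\Psi)=\Psi_1(\frac12)/\Phi_1(\frac12)$. For $0<\delta<4\pi$, let $\T_\delta$ be the set of smooth symmetric conformal immersions of $S^2$ such that
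\[
W(\Psi)\leq4\pi k+\delta,\qquad \ell(\Psi)>0,\qquad \Psi/\ell(\Psi)\in\U,\qquad \Psi_1(1)\leq0 .
\]
\end{defi}

This set is invariant under dilations. The last condition says that the cap attached to the end $z=1$ bends back across the axis.

\begin{prop}\label{compact}
Let $\delta_j\to0$ and $\Psi_j\in\T_{\delta_j}$ with $\ell(\Psi_j)=1$. Then:
\begin{itemize}
\item[\rm(a)] $\Psi_j\rightharpoonup\Phi$ in $W^{2,2}_{\rm loc}(S^2\setminus E)$, and the $u_j$ are locally uniformly bounded there and converge weakly to $u_\Phi$ in $W^{1,2}_{\rm loc}$;
\item[\rm(b)] $|\Ao_j|^2d\mu_j\rightharpoonup|A_\Phi|^2d\mu_\Phi$ as measures on $S^2$, and $|A_j|^2d\mu_j$ concentrates at no point of $S^2\setminus E$;
\item[\rm(c)] $\Psi_j(1)\neq0$ for large $j$.
\end{itemize}
\end{prop}

\begin{proof}
It suffices to argue along subsequences. The measures $|A_j|^2d\mu_j$ have bounded mass, so we may assume that they converge. Let $S$ be the finite $G$-invariant set of atoms of mass at least $\eps_*$. Write the induced metrics as $e^{2u_j}$ times the round metric. By Liouville's equation, $u_j-c_j$ is bounded in $W^{1,1}(S^2)$ for suitable constants $c_j$. By lemma \ref{helein} it is then bounded in $L^\infty_{\rm loc}\cap W^{1,2}_{\rm loc}(S^2\setminus S)$.

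Choose a compact set $B'\subset B\setminus S$ with $\|\nabla\Phi\|_{L^4(B')}>2\eta$. Then $\eta\leq\|\nabla\Psi_j\|_{L^4(B')}\leq C$, so $c_j$ is bounded. Hence $\Psi_j$ converges weakly in $W^{2,2}_{\rm loc}(S^2\setminus S)$ to a symmetric conformal immersion $X$. It belongs to $\U$, and $\W(X)\leq4\pi k$ by lower semicontinuity.

The image of the segment $[\frac12,1]$ under $\Psi_j$ lies in $\{x_2=0\}$. Its first coordinate is positive at $\frac12$ and non-positive at $1$. So some point of the segment is mapped to $\pm h_je_3$, with $h_j\geq0$. By symmetry, both $h_je_3$ and $-h_je_3$ have at least $k$ preimages, and \eqref{LY} gives
\begin{equation}\label{defect}
\int(H_j^{\pm h_je_3})^2\,d\mu_j\leq W(\Psi_j)-4\pi k\leq\delta_j .
\end{equation}
If $h_j$ had a bounded subsequence, $X$ would contradict lemma \ref{rigid} (ii). Thus $h_j\to\infty$. This proves (c), since $\Psi_j(1)=0$ would allow the choice $h_j=0$. Now \eqref{defect} shows that $X$ is minimal, so $X=\Phi$ by lemma \ref{rigid} (i).

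Any limit of $|\Ao_j|^2d\mu_j$ dominates $|A_\Phi|^2d\mu_\Phi$, and both measures have mass $8\pi(k-1)$. They are therefore equal. Finally let $p\notin E$, and let $\chi$ be a cut-off function equal to $1$ near $p$, supported in a small disc around $p$. In a conformal coordinate, \eqref{basic} gives
\[
\int\chi|A_j|^2d\mu_j=2\int\chi|\Ao_j|^2d\mu_j+2\int\nabla\chi\cdot\nabla u_j\longrightarrow\int\chi|A_\Phi|^2d\mu_\Phi .
\]
So there is no atom at $p$. Hence $S\subset E$, and (a) and (b) follow.
\end{proof}

The argument leading to \eqref{defect} also shows that $W\geq4\pi k$ on $\T_\delta$.

\subsection{Initial data and invariance under the flow}

For a symmetric immersion $\Psi$ of $S^2$, there is a unique orientation-preserving diffeomorphism $\varphi$ fixing $0$, $1$ and $\infty$ such that $\Psi\circ\varphi$ is conformal. It depends continuously on $\Psi$ in the smooth topology \cite{EE}. It also commutes with $G$. Indeed, the conjugate of each generator is a conformal or anticonformal automorphism, which is determined by its action on the three points and, for the rotation, by its angle at $0$. We say that $\Psi$ lies in $\T_\delta$ if $\Psi\circ\varphi$ does, and we set $\ell(\Psi)=\ell(\Psi\circ\varphi)$.

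\begin{prop}\label{invariant}
For every small $\delta>0$, the set $\T_\delta$ contains an immersion with $W<4\pi k+\delta$. A Willmore flow that starts in $\T_\delta$ stays in $\T_\delta$ for all $t<T$.
\end{prop}

\begin{proof}
Let $\tau>0$ be small, $r=\tau^{1/3}$ and $y=(x_2,x_3)$. By \eqref{exp}, the end $z=1$ of $\tau\Phi$ is a graph $x_1=f(y)$ over $\{|y|\geq r\}$. On $\{r\leq|y|\leq2r\}$ we have
\[
|\nabla^if|\leq C\tau|\log\tau|\,r^{-i}\leq Cr^{2-i},\qquad i=0,1,2 .
\]
Near the origin, the unit sphere centred at $-e_1$ is the graph of $\sqrt{1-|y|^2}-1$, whose derivatives are also $O(r^{2-i})$ there. We interpolate between the two graphs with a radial cut-off and close the end with the rest of this sphere. We treat the other ends by symmetry.

The result is a symmetric immersion $\Psi^\tau$ of $S^2$ with $W\leq4\pi k+Cr^2$ and $\Psi^\tau(1)=-2e_1$. It equals $\tau\Phi$ outside discs that shrink to $E$. Outside these discs, the inverse of the associated diffeomorphism $\varphi_\tau$ is holomorphic and injective. It fixes $0$, $\infty$ and, as it commutes with $G$, also $e^{i\pi/k}$. So it converges to the identity locally uniformly on $S^2\setminus E$. Hence $\tau^{-1}\Psi^\tau\circ\varphi_\tau\to\Phi$ smoothly on $B$, and $\Psi^\tau\in\T_\delta$ for small $\tau$.

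By uniqueness the flow preserves the symmetry, and it decreases $W$. The set of times at which $\Psi_t\in\T_\delta$ is closed in $[0,T)$: the scale $\ell$ cannot vanish at a limit time, since $|\Psi_t|\leq C\ell(\Psi_t)$ on $B$. To see that the set is open, note that $\Psi(1)$ lies on the $x_1$-axis for every symmetric $\Psi$. Proposition \ref{compact} then shows that for small $\delta$, every $\Psi\in\T_\delta$ satisfies the strict inequalities
\[
\|\Psi/\ell(\Psi)-\Phi\|_{W^{1,4}(B)}<\eta,\qquad \Psi_1(1)<0. \qedhere
\]
\end{proof}

\section{Lower bound for the gradient}\label{gradient}

We prove theorem \ref{grad} by contradiction. The inequality is scale invariant. So we suppose throughout this section that $\delta_j\to0$, $\Psi_j\in\T_{\delta_j}$, $\ell(\Psi_j)=1$ and
\begin{equation}\label{contra}
\|\E_j\|\,\Area(\Psi_j)\log(2+\Area(\Psi_j))\longrightarrow0 .
\end{equation}
We usually drop the index $j$, which is taken large. Constants do not depend on $j$. By symmetry it is enough to study the end $z=1$. We use the coordinate $w=\log z$, in which the symmetry $z\mapsto1/z$ reads $w\mapsto-w$.

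\subsection{Inversion of the caps}

\begin{lemma}\label{caps}
Let $\eps=1/|\Psi(1)|$ and $\rho=|w|+\eps$. Then $\eps\to0$, $\Area(\Psi)\asymp\eps^{-2}$ and $\|\E\|=o(\eps^2/|\log\eps|)$. On a fixed disc $D_{r_1}$,
\begin{equation}\label{rough}
e^u\asymp\rho^{-2},\qquad |A|\leq C\rho ,
\end{equation}
and $|A|$ is uniformly bounded on compact subsets of $S^2\setminus E$.
\end{lemma}

\begin{proof}
Let $\tilde\Psi=\Psi/|\Psi|^2$, whose conformal factor is given by $\tilde u=u-\log|\Psi|^2$. For small $r$, let $\chi$ be a standard cut-off function equal to $1$ on $D_r$ and supported in $D_{2r}$. For large $j$, $\Psi$ has no zero in $D_{2r}\setminus D_r$. If it has $N$ zeros in $D_r$, then
\[
\int\nabla\chi\cdot\nabla\tilde u=4\pi N+\int\chi\tilde K\,d\tilde\mu\geq4\pi N-\frac12\int\chi|\Ao|^2d\mu .
\]
By \eqref{exp}, $u_\Phi-\log|\Phi|^2$ has bounded gradient near $w=0$, so the limit of the left-hand side is $O(r)$. With proposition \ref{compact} (b), we obtain first $N=0$ and then, by \eqref{basic},
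\begin{equation}\label{noconc}
\lim_{r\to0}\limsup_j\int_{D_r}|\tilde A|^2d\tilde\mu=0 .
\end{equation}
As $\tilde u$ is bounded on a small fixed circle, lemma \ref{helein} and the maximum principle bound it inside. By lemma \ref{bilip}, $\tilde\Psi$ is uniformly bi-Lipschitz on a fixed disc. It converges to $\Phi/|\Phi|^2$, so $\eps=|\tilde\Psi|_{w=0}\to0$. Moreover
\[
2|\tilde\Psi(w)|\geq|\tilde\Psi(w)-\tilde\Psi(-w)|\geq c|w|,\qquad \big||\tilde\Psi(w)|-\eps\big|\leq C|w| ,
\]
so $|\tilde\Psi|\asymp\rho$. Therefore
\begin{equation}\label{chord}
e^u\asymp\rho^{-2},\qquad|\Psi(w)-\Psi(w')|\asymp\frac{|w-w'|}{\rho(w)\rho(w')} .
\end{equation}
The estimate on the area follows, and \eqref{contra} gives the one on $\|\E\|$.

For the curvature we use \cite[theorem 2.10]{KS1}. It states that if the preimage of a ball of radius $R$ is relatively compact and carries a small enough amount of $\int|A|^2d\mu$, then on the concentric ball of half the radius,
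\[
|A|^2\leq C\left(\|\E\|+R^{-2}\|A\|_{L^2}\right)\|A\|_{L^2} .
\]
The formula for the normal of an inverted surface gives $|\nabla n|\leq|\nabla\tilde n|+C/\rho$. So by \eqref{noconc}, $\int|A|^2d\mu$ is small on the disc of centre $w\in D_{r_1}$ and radius $\theta\rho(w)$, when $r_1$ and $\theta$ are small constants. By \eqref{chord}, the estimate applies to the restriction of $\Psi$ to this disc with $R\asymp1/\rho(w)$. It gives $|A|\leq C\rho$. Away from $E$ it applies with $R\asymp1$, by proposition \ref{compact} and lemma \ref{bilip}.
\end{proof}

\subsection{Decay of the curvature in the necks}

Let $V=e^{2u}|\Ao|^2$, so that
\begin{equation}\label{Heq}
\Delta H=-VH+e^{2u}\E .
\end{equation}
For $s\in\{\eps,2\eps,4\eps,\dots\}$, let $\Omega_s=\{s\leq\rho<2s\}$, intersected with the disc under consideration, and let $[F]_s=s\|F\|_{L^2(\Omega_s)}$. By \eqref{rough},
\begin{equation}\label{bracket}
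[V]_s\leq C\Big(\int_{\Omega_s}V\Big)^{1/2},\qquad[e^{2u}\E]_s\leq C\frac{\|\E\|}{s}=o(1)\frac{\eps^2}{s}.
\end{equation}
We use the weight
\[
\omega(s)=s^{7/4}+\eps^{3/4}s^{1/4}.
\]
Both exponents of $s$ lie strictly between $0$ and $2$, the first two degrees of even harmonic polynomials.

\begin{lemma}\label{decay}
On a fixed disc, $|A|\leq C\omega(\rho)$ and $\|\nabla H\|_{L^4(\Omega_s)}\leq Cs^{-1/2}\omega(s)$.
\end{lemma}

\begin{proof}
Let $r_0\leq r_1$ be a radius to be chosen, and let $N=\sup_{D_{r_0}}|H|/\omega(\rho)$. By \eqref{bracket}, $F=\Delta H$ satisfies $[F]_s\leq(\kappa N+1)\,\omega(s)$ on $D_{r_0}$. Here $\kappa$ is as small as we wish when $r_0$ is small, by proposition \ref{compact} (b). Since $F$ is even,
\[
P(w)=\frac1{4\pi}\int_{D_{r_0}}\log\Big|1-\frac{w^2}{\zeta^2}\Big|\,F(\zeta)\,d\zeta_1d\zeta_2
\]
solves $\Delta P=F$, with $P(0)=0$. Write $\rho=\rho(w)$. The $L^2(\Omega_s)$ norm of the kernel is at most $Cs\log(8\rho/s)$ if $s\leq4\rho$, and at most $C\rho^2/s$ if $s>4\rho$. Summing over $s$ gives $|P|\leq C_0(\kappa N+1)\,\omega(\rho)$, with an absolute constant $C_0$. The function $H-P$ is even and harmonic, so
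\[
|H(w)-P(w)-H(0)|\leq C_0\frac{|w|^2}{r_0^2}\sup_{D_{r_0}}|H-P| .
\]
We have $|H(0)|\leq C\eps\leq C\omega(\rho)$, $|H|\leq C$ and $|w|^2r_0^{-2}\omega(2r_0)\leq4\omega(\rho)$. It follows that $N\leq C_1\kappa N+C(r_0)$, with $C_1$ absolute. Choosing $r_0$ small, we get $|H|\leq C\omega(\rho)$. Interior estimates for \eqref{Heq} now give the bound for $\nabla H$ on $D_{r_0/2}$.

The Hopf differential $\phi=\langle\partial_w^2\Psi,n\rangle$ is even, and satisfies $|\Ao|^2=8e^{-4u}|\phi|^2$ and the Codazzi equation $\partial_{\bar w}\phi=\frac12e^{2u}\partial_wH$. We apply the Cauchy--Pompeiu formula to the even function $w^2\phi$ on $D_{r_0/2}$. For $\eps\leq|w|\leq r_0/4$, it gives
\[
|w^2\phi(w)|\leq C+\frac1\pi\int_{D_{r_0/2}}\frac{|\zeta|}{|\zeta^2-w^2|}\,|\zeta^2\partial_{\bar\zeta}\phi|\,d\zeta_1d\zeta_2 .
\]
On $\Omega_s$, the kernel has $L^{4/3}$ norm at most $Cs^{5/2}/\max(s,\rho)^2$, and the other factor has $L^4$ norm at most $Cs^{-5/2}\omega(s)$. Hence
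\[
|w^2\phi(w)|\leq C+C\sum_s\frac{\omega(s)}{\max(s,\rho)^2}\leq C\frac{\omega(\rho)}{\rho^2},
\]
that is, $|\Ao|\leq C\omega(\rho)$. For $|w|\leq\eps$, this bound is contained in \eqref{rough}.
\end{proof}

\subsection{Proof of theorem \ref{grad}}

We need one property of the Jacobi operator of $\Phi$. It is a special case of well-known computations (see \cite{MR}).

\begin{lemma}\label{jacobi}
A bounded $G$-invariant solution of $\Delta_{g_\Phi}h+|A_\Phi|^2h=0$ is zero.
\end{lemma}

\begin{proof}
Only the Fourier modes $e^{im\arg z}$ with $m\in k\mathbb{Z}$ occur. With $t=(k-1)\log|z|$ and $\lambda=|m|/(k-1)$, their coefficients solve
\[
h_m''-\lambda^2h_m+\frac{2}{\cosh^2t}\,h_m=0 .
\]
If $m\neq0$, then $\lambda>1$, and no non-zero combination of the solutions $e^{\pm\lambda t}(\lambda\mp\tanh t)$ is bounded. If $m=0$, the bounded solutions are the multiples of $\tanh t$, which is odd under $z\mapsto1/\bar z$.
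\end{proof}

\begin{proof}[Proof of theorem \ref{grad}]
Let $\chi$ be a radial cut-off function equal to $1$ on $D_{\sqrt\eps}$ and supported in $D_{2\sqrt\eps}$. We first estimate the flux
\[
m=\int\chi\,\Delta H=-\int\nabla\chi\cdot\nabla H .
\]
The conservation law associated with translations \cite{Riviere} is
\[
e^{2u}\E\,n=\operatorname{div}\left(n\nabla H-H\nabla n-H^2\nabla\Psi\right).
\]
On the support of $\nabla\chi$ we have $\omega\asymp\eps^{7/8}$ and $e^u|A|\leq C\eps^{-1/8}$, so $n$ oscillates there by at most $C\eps^{3/8}$. Testing the conservation law with $\chi$ and using lemma \ref{decay}, we obtain
\begin{equation}\label{flux}
|m|\leq\|\E\|\Area(\Psi)^{1/2}+C\eps^{5/4}=o\big(\eps/|\log\eps|\big).
\end{equation}

Let $M=\max_{S^2}|H|$. Since $4\pi\leq W\leq M^2\Area(\Psi)$, we have $M\geq c\eps$. For $s\leq4\sqrt\eps$, lemma \ref{decay} gives $[V]_s\leq C(\eps/s)^{3/2}$, while \eqref{bracket} and proposition \ref{compact} (b) give $[V]_s=o(1)$. So $[V]_s\leq o(1)\,\eps/s$, and by \eqref{Heq},
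\[
[\chi\Delta H]_s\leq o(M)\,\eps/s
\]
uniformly in $s$. In particular $\|\chi\Delta H\|_{L^1}=o(M)$. The function $\zeta\mapsto\log(|w-\zeta|/\rho(w))$ has $L^2(\Omega_s)$ norm at most $Cs\log(2s/\eps)$. Together with \eqref{flux}, this yields
\begin{equation}\label{pot}
\Big|\int\log|w-\zeta|\,(\chi\Delta H)(\zeta)\,d\zeta_1d\zeta_2\Big|\leq|m\log\rho(w)|+o(M)\sum_s\frac\eps s\log\frac{2s}\eps=o(M)
\end{equation}
uniformly on $D_{r_1}$.

We now extend $\chi$ to the other ends by symmetry, and read \eqref{Heq} on the round sphere, with densities taken relative to the round metric:
\[
\Delta H+UH=\Theta,\qquad U=(1-\chi)V,\qquad\Theta=\chi\Delta H+(1-\chi)e^{2u}\E .
\]
By lemma \ref{decay}, $U\leq C\rho^{-1/2}$ near the ends, and by lemma \ref{caps} it is bounded elsewhere. So $U$ is bounded in $L^2(S^2)$. By proposition \ref{compact} (b), it converges weakly to the density of $|A_\Phi|^2d\mu_\Phi$. Let $\mathcal G$ be the Green operator of $\Delta$ on $S^2$. We have $\|(1-\chi)e^{2u}\E\|_{L^2(S^2)}\leq C\|\E\|/\eps=o(M)$, so \eqref{pot} gives $\|\mathcal G\Theta\|_\infty=o(M)$.

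The functions $h_j=H_j/M_j$, with means $\bar h_j$, therefore satisfy
\[
h_j=\bar h_j-\mathcal G(U_jh_j)+o(1)\quad\text{uniformly on }S^2 .
\]
The operator $\mathcal G:L^2\to C^0$ is compact. So a subsequence converges uniformly to a $G$-invariant Jacobi field $h$ of $\Phi$ with $\max|h|=1$. This contradicts lemma \ref{jacobi}.
\end{proof}

\section{Blow-up limits}\label{blowup}

\subsection{Introduction and definitions}

We collect the known results used in this section. Bryant's quartic differential can be written in terms of the Hopf differential as
\begin{equation}\label{Q}
\Q=\left(e^{-2u}\big(\phi\,\phi_{z\bar z}-\phi_z\phi_{\bar z}\big)+\tfrac14H^2\phi^2\right)dz^4 ,
\end{equation}
up to a constant factor (see \cite{MiRi}). It satisfies $|\Q|_g\leq C(|A||\nabla_g^2A|+|\nabla_gA|^2+|A|^4)$.

\begin{theorem}\label{known}
There are constants $\eps_0,\eps_1\in(0,1)$ such that the following holds.
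\begin{itemize}
\item[\rm 1)] {\rm(\cite[section 4]{KS1}, \cite{KS2})} Suppose that for every $r>0$, some surface $\Psi_t$ of a Willmore flow has more than $\eps_1$ of $\int|A|^2d\mu$ in a ball of radius $r$. Then the flow has a blow-up. The hypothesis holds whenever $T<\infty$.
\item[\rm 2)] {\rm(\cite[sections 2 and 3]{KS1})} Let $X$ be a connected proper Willmore immersion with $\int|A|^2d\mu<\infty$. Then $|\nabla_g^iA|=o(|X|^{-i-1})$ as $|X|\to\infty$, for all $i\geq0$. If $\int|\Ao|^2d\mu<\eps_0$, then $X$ is a plane or a round sphere.
\item[\rm 3)] {\rm(\cite{Huber}, \cite{MS})} A complete connected oriented immersed surface with $\int|A|^2d\mu<\infty$ is conformally a finitely punctured closed Riemann surface. At each puncture, $|X|\asymp|w|^{-m}$ and $e^u\asymp|w|^{-m-1}$ for an integer $m\geq1$.
\item[\rm 4)] {\rm(\cite{Bryant})} On a Willmore surface, $\Q$ is holomorphic. If the surface is connected and not totally umbilic, and $\Q\equiv0$, then either $H\equiv0$ or $H^y\equiv0$ for some $y\in\R^3$.
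\end{itemize}
\end{theorem}

Statement 4) is local: the dual surface is constant on the non-umbilic set, and the conclusion extends by analyticity. If we set $H^\infty=H$, the point $y\in\R^3\cup\{\infty\}$ with $H^y\equiv0$ is unique. Indeed, if there were two, sending one of them to $\infty$ would produce a minimal cone, which is flat.

\subsection{Identification of the limits}

\begin{prop}\label{ident}
If $\delta$ is small, every blow-up of a flow in $\T_\delta$ equals $\Phi$, up to translation, dilation and reparametrisation.
\end{prop}

\begin{proof}
By proposition \ref{compact} (b), there is $\rho_0>0$ such that for small $\delta$, every $\Psi\in\T_\delta$ has at most $\eps_0/2$ of $\int|\Ao|^2d\mu$ on each disc of radius $\rho_0$ in $S^2$.

Let $\hat\Psi:\hat\Sigma\to\R^3$ be a blow-up. It is the limit of $r_j^{-1}(\Psi_j-x_j)\circ\varphi_j$, where the $\Psi_j\in\T_\delta$ are conformally parametrised and the $\varphi_j$ embed an exhaustion of $\hat\Sigma$ into $S^2$. In particular $\hat\Psi$ has finite total curvature. Let $\Sigma_0$ be a component that is not a plane. It is not a round sphere, since then the whole surfaces would converge and $W(\Psi_j)\to4\pi$. Hence $\int_{\Sigma_0}|\Ao|^2d\mu\geq\eps_0$.

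\emph{Step 1: the limit is symmetric.} Compact subsets of $\Sigma_0$ embed in $S^2$. So by theorem \ref{known}, $\Sigma_0$ is conformally a finitely punctured sphere. On its compact subsets, the $\varphi_j$ are quasiconformal with dilatation tending to $1$, and we may assume that they preserve the orientation. After a normalisation at three points by M\"obius maps $T_j$, a subsequence of $T_j\circ\varphi_j$ converges to a conformal embedding \cite[chapter II.5]{LV}. Along a further subsequence, $T_j^{-1}$ converges either to a M\"obius map, or to a constant locally uniformly away from one point. The second case would give $\int_{\Sigma_0}|\Ao|^2d\mu\leq\eps_0/2$, so the first one holds.

We may therefore identify $\Sigma_0$ with $S^2\setminus P$, with $P$ finite, in such a way that $r_j^{-1}(\Psi_j-x_j)$ converges locally uniformly to the proper conformal Willmore immersion $X=\hat\Psi|_{\Sigma_0}$. The average of $\Psi_j$ over any $G$-orbit is zero, so $x_j/r_j$ converges, and after a translation we can take $x_j=0$. Then $X$ is symmetric and, by properness, $P$ is $G$-invariant.

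On $B$ we have $|\Psi_j|\asymp\ell(\Psi_j)$, so $\ell(\Psi_j)\asymp r_j$. After a dilation we can take $r_j=\ell(\Psi_j)$. Then $X\in\U$, and in particular $0,\infty\notin P$. By lower semicontinuity,
\begin{equation}\label{lsc}
\W(X)\leq\W(\hat\Psi)\leq4\pi k+\delta<4\pi(k+1),
\end{equation}
so $\#P\leq k$ by \eqref{ends}.

\emph{Step 2: $\Q$ vanishes.} At a point of $P$, statements 2) and 3) of theorem \ref{known} show that the coefficient of $\Q$ is $o(e^{4u}|X|^{-4})=o(|w|^{-4})$. So $\Q$ has a pole of order at most $3$ there.

Next, $\phi\,dz^2$ is invariant under $z\mapsto e^{2\pi i/k}z$. The Taylor series of $\phi$ at $0$ thus contains only monomials $z^a\bar z^b$ with $a-b\equiv-2\pmod k$. Setting $\bar z=0$ in the formal series, we find
\[
\phi=O(z^{k-2}),\qquad\phi_z=O(z^{k-3}),\qquad\phi_{\bar z}=O(z^{k-1}),\qquad\phi_{z\bar z}=O(z^{k-2}).
\]
Since $\Q$ is holomorphic, \eqref{Q} shows that it vanishes to order at least $2k-4$ at $0$, and likewise at $\infty$. If $\Q$ were not zero, its divisor would have degree at least $2(2k-4)-3k=k-8$. But a non-zero meromorphic quartic differential on $S^2$ has degree $-8$. Hence $\Q\equiv0$.

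\emph{Step 3: conclusion.} There is a unique $y\in\R^3\cup\{\infty\}$ with $H^y\equiv0$. It is fixed by $G$, so $y=0$ or $y=\infty$. The first case is excluded by lemma \ref{rigid} (ii) with $h=0$. So $X$ is minimal, and $X=\Phi$ by \eqref{lsc} and lemma \ref{rigid} (i). By \eqref{ends}, $\W(\Phi)=4\pi k$, and any other component of $\hat\Sigma$ would add at least $4\pi$ to $\W(\hat\Psi)$. By \eqref{lsc} there is none.
\end{proof}

\subsection{Proof of main theorem \ref{main}}

\begin{proof}
We may decrease $\delta$ so that theorem \ref{grad} and propositions \ref{invariant} and \ref{ident} apply. By proposition \ref{compact}, we may also assume that there is $R$ such that every $\Psi\in\T_\delta$ has more than $1$ of $\int|A|^2d\mu$ in the ball of radius $R\,\ell(\Psi)$ about the origin. Let $\Psi_0\in\T_\delta$ with $W(\Psi_0)<4\pi k+\delta$. Its flow stays in $\T_\delta$, so every blow-up is the $k$-noid.

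Suppose that there is no blow-up. By statement 1) of theorem \ref{known}, $T=\infty$ and $\ell(\Psi_t)\geq\ell_0>0$ for all $t$. Let $a(t)=\Area(\Psi_t)$. By \eqref{evol} and theorem \ref{grad},
\[
|a'|\leq C\|\E\|,\qquad\|\E\|\geq\frac{c}{a\log(2+a/\ell_0^2)} .
\]
Multiplying these bounds, we get
\[
\int_0^\infty\frac{|a'|}{a\log(2+a/\ell_0^2)}\,dt\leq C\int_0^\infty\|\E\|^2\,dt\leq C\,W(\Psi_0).
\]
As $\int^\infty da/(a\log a)$ diverges, $a$ is bounded. Then $\|\E\|$ is bounded below by a positive constant, which contradicts $\int_0^\infty\|\E\|^2dt<\infty$. So a blow-up exists.

Conversely, suppose that a flow of closed surfaces has the $k$-noid as a blow-up. By lower semicontinuity, $4\pi k=\W(\Phi)\leq\lim_{t\to T}W(\Psi_t)$. The flow is not stationary, so $W(\Psi_0)>4\pi k$.
\end{proof}

\begin{rem}
The proof applies to every initial datum in $\T_\delta\cap\{W<4\pi k+\delta\}$. By the strict inequalities at the end of the proof of proposition \ref{invariant}, this set is open among smooth symmetric immersions.
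\end{rem}

\end{document}
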